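\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{Thm}{Theorem}
\newtheorem{Cor}{Corollary}
\newtheorem{Lem}{Lemma}
\newtheorem{Prop}{Proposition}
\theoremstyle{remark}
\newtheorem{Rem}{Remark}
\newtheorem{Ex}{Example}

\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Gm}{\mathbb G_m}
\newcommand{\PP}{\mathbb P}
\newcommand{\VV}{\mathbb V}
\newcommand{\kk}{\Bbbk}
\newcommand{\B}{\mathcal B}
\newcommand{\D}{\mathcal D}
\newcommand{\N}{\mathcal N}
\newcommand{\X}{\mathcal X}
\newcommand{\G}{\mathcal G}
\newcommand{\OO}{\mathcal O}
\newcommand{\cc}{{\underline c}}
\newcommand{\one}{\mathbf 1}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\wt}{wt}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Hom}{Hom}

\title[Based rings of cells]{Based rings of two-sided cells in classical affine Weyl groups}
\author{Claude}
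\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The description of perverse sheaves on affine flags by coherent sheaves reduces Lusztig's asymptotic Hecke ring to a finite centrally extended set attached to each nilpotent orbit. We compute this set for all nilpotent orbits of the symplectic and orthogonal groups. Its orbits are labelled by pairs of crossingless matchings, and their multiplicities are given by a closed formula of Pfaffian type. This determines the based ring of every two-sided cell in these types. We deduce exactly which of these cells satisfy Lusztig's 1989 conjecture on the based ring. In particular, all finite cells do.
\end{abstract}

\maketitle
\tableofcontents

\section{Statements}

\subsection{Notation and known results}\label{setup}
Varieties are quasi-projective over $\C$ and may be reducible; $\chi$ is the Euler characteristic with compact supports. Let $G$ be a connected semisimple group, playing the part of the Langlands dual group in \cite{Be}. Let $W=W_f\ltimes X^*(T)$ be the extended affine Weyl group. Two-sided cells of $W$ correspond to nilpotent orbits of $G$ \cite{L}. We fix a cell $\cc$ and a nilpotent element $e$ in its orbit. Let $F$ be the centralizer of an $\mathfrak{sl}_2$-triple containing $e$, let $\B_e$ be the Springer fibre, and let $J_\cc$ be Lusztig's based ring of $\cc$.

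For an algebraic group $\Gamma$, a \emph{$\Gamma$-algebra} is a finite dimensional semisimple algebra $R$ with an algebraic action of $\Gamma$. The group permutes the set $Y$ of simple $R$-modules. The stabilizer $\Gamma_y$ acts projectively on the module $y$, so it acquires a central extension by $\C^\times$. This structure on $Y$ is a \emph{centrally extended set} \cite{BO}; it is equivalent to $R$ up to equivariant Morita equivalence. Write $K_\Gamma(Y\times Y)$ for the Grothendieck ring of equivariant $R$-bimodules. A basis element is given by the orbit of a pair $(y,y')$ and an irreducible projective representation of $\Gamma_y\cap\Gamma_{y'}$, with multiplier the difference of the two extensions.

Let $S$ be the Slodowy slice at $e$ in the nilpotent cone, and $\widetilde S$ its preimage in the Springer resolution. The variety $\widetilde S$ is smooth. The group $F\times\Gm$ acts on it, and $\Gm$ contracts $S$ to $e$. We use two known results.

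\smallskip
(A) \cite[Theorem 1.5.1]{BM} The noncommutative Springer resolution gives an $F\times\Gm$-equivariant tilting bundle $\mathcal E$ on $\widetilde S$. Thus $R\Hom(\mathcal E,-)$ identifies $D^b(Coh\,\widetilde S)$ with the derived category of finitely generated modules over $A=\End(\mathcal E)^{op}$.

\smallskip
Let $R_e$ be the fibre of $A$ at $e$ modulo its radical, and let $Y_e$ be the corresponding centrally extended $F$-set.

\smallskip
(B) \cite{BO,BL} There is an isomorphism of based rings $J_\cc\cong K_F(Y_e\times Y_e)$. The left cells in $\cc$ correspond to the orbits of $F$ on $Y_e$.\footnote{If $G$ is not simply connected, tensor the summands of the tilting bundle with representations of the simply connected cover so that it becomes $G$-equivariant. Then (B) for $G$ is the part of (B) for the cover on which the kernel of the covering acts trivially.}

\smallskip
Statement (B) ends a line of work which begins with \cite{Be1} and \cite[Corollary 2]{Be}. The existence of some such set is proved in \cite{BO}. Its identification with $Y_e$ is in \cite{BL} and rests on \cite{Be2}; see also \cite{BKK}. To know $J_\cc$, it remains to find $Y_e$. We do this for the symplectic and orthogonal groups.

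\subsection{Sign changes and crossingless matchings}\label{signs}
From now on $G=Sp(V)$ or $SO(V)$, and $n=\lfloor\dim V/2\rfloor$. Call a Jordan block of $e$ \emph{good} if its size is even in the symplectic case, and odd in the orthogonal case. The other blocks come in pairs of equal size $d$. Put $\beta=\prod 2^d/d!$, the product over these pairs.

Let $\lambda_1\ge\dots\ge\lambda_k$ be the sizes of the good blocks, followed by zeros so that $k$ is even. We append at least one zero in the symplectic case, exactly one if $\dim V$ is odd, and none in the even orthogonal case. If $k=0$, then $F$ is a product of symplectic groups and $Y_e$ consists of $\chi(\B_e)$ fixed points with split extensions. So in \S\S\ref{signs}--\ref{main} we assume $k>0$.

Choose an orthogonal decomposition $V=V^{(1)}\oplus\dots\oplus V^{(k)}\oplus V^{bad}$ of $\mathfrak{sl}_2$-modules with $\dim V^{(i)}=\lambda_i$. Let $E$ be the group of subsets of $\{1,\dots,k\}$ under symmetric difference, and $E^0$ the subgroup of subsets of even size. A subset $g$ acts by $-1$ on $V^{(i)}$ for $i\in g$, and trivially on the other summands. This gives a homomorphism $E^0\to F$; for odd $\dim V$ we compose with the projection $O(V)=SO(V)\times\{\pm1\}\to SO(V)$. It is surjective on groups of components.

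A transitive centrally extended $E^0$-set is the same as a subgroup $H$ with an alternating form $\omega:H\times H\to\Z/2$. Here $H$ is the stabilizer and $\omega$ is the commutator of its extension.

Let $D,D'$ be crossingless perfect matchings of $\{1,\dots,k\}$. For an arc $\alpha=\{i<j\}$ of $D$, let $I(\alpha)$ be the open interval $(i,j)$ if $i$ is odd, and the closed interval $[i,j]$ if $i$ is even. For an arc of $D'$ use the opposite rule. Define $y(D,D')$ by
\[
H=\langle\text{arcs of $D$ and of $D'$}\rangle,\qquad \omega(\alpha,h)=|I(\alpha)\cap h|\bmod 2 .
\]
Lemma \ref{planar} shows that $\omega$ is well defined and that different pairs give different sets.

\subsection{The set $Y_e$}\label{main}
Let $\D$ be the free abelian group on crossingless matchings. Let $U_j$ be the Temperley--Lieb operators on $\D$ with loop value $2$. Thus $U_jD=2D$ if $\{j,j+1\}$ is an arc of $D$. Otherwise $U_j$ replaces the arcs $\{j,a\},\{j+1,b\}$ by $\{j,j+1\},\{a,b\}$. The operators
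\[
\sigma_j=-(1-U_j)\otimes(1-U_j)
\]
define an action of the symmetric group $S_k$ on $\D\otimes\D$.

For $0\le t\le k/2$, let $D_t$ have the arcs $\{1,2\},\dots,\{2t-1,2t\}$ and, if $2t<k$, the arcs $\{2t+1,k\}$ and $\{2t+2,2t+3\},\dots,\{k-2,k-1\}$.

A \emph{pairing} $\pi$ is a set of disjoint pairs $\{i_1<j_1\},\dots,\{i_t<j_t\}$ of indices with $\lambda_i\neq0$. In the orthogonal case we require that at most one such index is left unpaired. Let $i_1<\dots<i_t$, and let $l_1<l_2<\dots$ be all the unpaired indices. Let $w_\pi\in S_k$ be the permutation with values $i_1,j_1,\dots,i_t,j_t,l_1,l_2,\dots$. Put
\[
\langle\pi\rangle=w_\pi(D_{k/2}\otimes D_t),\qquad
\wt(\pi)=\prod_p r(\lambda_{i_p},\lambda_{j_p})\prod_p u(\lambda_{l_p}),
\]
where, for $a\ge b$ and $m=(a+b)/2$,
\[
r(a,b)=\frac1{m!}\sum_{0\le i<b/2}\binom mi,\qquad u(a)=\frac1{\lfloor a/2\rfloor!}.
\]

\begin{Thm}\label{thmY}
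a) A centrally extended $F$-set is determined by its pull-back to $E^0$, and this pull-back has the same orbits.

b) The pull-back of $Y_e$ is the disjoint union, over all pairs $(D,D')$, of $N(D,D')$ copies of $y(D,D')$, where
\begin{equation}\label{formula}
\sum_{D,D'}N(D,D')\,D\otimes D'=n!\,\beta\sum_\pi\wt(\pi)\,\langle\pi\rangle .
\end{equation}
\end{Thm}

By (B), this determines $J_\cc$. For $Spin(V)$ the set $Y_e$ is pulled back from $SO(V)$. Together with Xi's result in type $A$ \cite{X}, the theorem therefore describes the asymptotic Hecke ring for every simply connected classical group.

Each left cell in $\cc$ now has a \emph{type} $(D,D')$. Let $\ell(D_1,D_2)$ be the number of cycles in the graph $D_1\cup D_2$.

\begin{Cor}\label{cells}
The cell $\cc$ contains exactly $N(D,D')$ left cells of type $(D,D')$. If $\cc$ is finite, that is, if $F$ is finite, then left cells $\Phi_1,\Phi_2$ of types $(D_1,D_1')$ and $(D_2,D_2')$ satisfy
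\[
|\Phi_1\cap\Phi_2^{-1}|=|F|\cdot 2^{\,\ell(D_1,D_2)+\ell(D_1',D_2')-k}.
\]
\end{Cor}

\begin{Ex}\label{three}
Let $G=Sp(V)$ and let $e$ have three blocks, all even. Take $k=4$, $P=\{12,34\}$ and $P'=\{14,23\}$. Then
\[
\langle\emptyset\rangle=P\otimes P',\quad \langle12\rangle=P\otimes P,\quad
\langle23\rangle=P'\otimes P',\quad \langle13\rangle=-(P-P')\otimes(P-P').
\]
The set $y(P,P')$ is a point with split extension, and $y(P',P)$ is a point with the spin extension. The other two sets have two points each. The multiplicities are as follows.
\[
\begin{array}{c|cccc}
e&(P,P')&(P',P)&(P,P)&(P',P')\\ \hline
(2,2,2)&9&3&0&0\\
(4,2,2)&16&4&0&2\\
(6,4,2)&75&15&21&5
\end{array}
\]
\end{Ex}

\begin{Rem}
The first line of the table is the cell in which a nontrivial extension was detected in \cite{BDD}; see also \cite{QX}. Recent work on individual cells includes \cite{Pa} and \cite{XZ}. The closest earlier work known to us is that of Hoang \cite{H}, motivated by \cite{L2}. He obtains a model of $Y_e$ from exceptional collections when $e$ has at most four blocks, and gives an algorithm for numerical invariants of $Y_e$ in general.
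\end{Rem}

\subsection{Lusztig's conjecture}
Lusztig conjectured \cite[10.5]{L} that $J_\cc\cong K_F(Y\times Y)$, as a based ring with anti-involution, for an \emph{ordinary} finite $F$-set $Y$. We call this the untwisted conjecture. It is known to fail in general \cite{BDD,QX}.

\begin{Thm}\label{thmL}
Let $G=Sp(V)$ or $SO(V)$. The untwisted conjecture holds for $\cc$ if and only if either $e$ has at most two good blocks, or the good blocks of $e$ have distinct sizes. In particular, it holds for every finite cell.
\end{Thm}

\begin{Rem}
In the second case the ordinary set $Y$ is usually not $Y_e$, and its cardinality exceeds $\chi(\B_e)$. For $e=(6,4,2)$ the set $Y_e$ has $142$ points, and $15$ of them carry a nontrivial extension. The proof replaces each of these $15$ by an ordinary orbit with four points.
\end{Rem}

\begin{Rem}
We do not treat exceptional groups, and we do not decide the untwisted conjecture for spin groups. Also, Theorem \ref{thmY} gives $J_\cc$ up to isomorphism of based rings. It does not say which element of $W$ corresponds to a given basis vector.
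\end{Rem}

\begin{Rem}
Several tools are borrowed. The invariant $\mu$ of \S\ref{measure} is a version of the categorical measures of \cite{BLL,BGLL}. Lemma \ref{inj} is in the spirit of \cite{TV}. Projecting a Springer fibre to the first line of the flag goes back to \cite{Sp}, and Euler characteristics of classical Springer fibres are computed in \cite{K}. Expanding products of Pfaffians in Temperley--Lieb diagrams is an idea of \cite{LP}. The two maps $\iota,\iota'$ below come from the Jordan--Wigner transformation.
\end{Rem}

\section{Proofs}

\subsection{Proof of Theorem \ref{thmY}(a)}
The group $\pi_0(F)$ is a quotient of $E^0$. So orbits and stabilizers can be read off from the pull-back, and it suffices to prove the following.

\begin{Lem}
Let $F'\subset F$ be an open subgroup, and $\bar E$ its intersection with the image of $E^0$. A central extension of $F'$ by $\C^\times$ which is abelian over $\bar E$ is split.
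\end{Lem}

\begin{proof}
The group $F^\circ$ is a product of symplectic groups and of groups $SO(M_d)$, where $M_d$ is the multiplicity space of the good blocks of size $d$. We have $F'=F^\circ\bar E$, and $\bar E$ contains the diagonal matrices of each $SO(M_d)$.

For $m\ge3$ the only nonsplit extension of $SO(m)$ comes from the spin group, and it is not abelian over the diagonal matrices. Hence our extension splits over $F^\circ$.

The splittings form a torsor under $X^*(F^\circ)=\bigoplus_{\dim M_d=2}\Z$. An element $g\in\bar E$ acts on the $d$-th summand by $\det(g|M_d)$. Conjugating a splitting by $\bar E$ gives a $1$-cocycle. Its $d$-th component vanishes on the kernel of this determinant and is constant on the complement. The constant is even, because lifts of $g$ and of $-1\in SO(M_d)$ commute. So the cocycle is a coboundary, and some splitting over $F^\circ$ is $\bar E$-invariant.

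The image of this splitting is normal. The quotient by it is an abelian extension of $\pi_0(F')$ by $\C^\times$, which splits.
\end{proof}

\subsection{Proof of Theorem \ref{thmY}(b)}
The Euler characteristics of fixed loci in $\B_e$ give a character of $Y_e$, but characters do not separate centrally extended sets. We therefore construct a finer additive invariant of varieties, whose value on $\B_e$ is $Y_e$. Cutting $\B_e$ into pieces, we show that only the sets $y(D,D')$ occur. Their characters are linearly independent, and this gives \eqref{formula}.

\subsubsection{}\label{lagr}
Let $\Gamma$ be an elementary abelian $2$-group, written additively. Let $B(\Gamma)$ be the free abelian group on transitive centrally extended $\Gamma$-sets. It is a ring under the tensor product of algebras. The \emph{character} of the basis element $(H,\omega)$ is the function on $\Gamma\times\Gamma$
\[
\ch(g,h)=|\Gamma/H|\,(-1)^{\omega(g,h)}\ \text{ for } g,h\in H,\qquad \ch(g,h)=0\ \text{ otherwise.}
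\]
This extends to a ring homomorphism on $B(\Gamma)$.

Equip $\VV_\Gamma=\Gamma\oplus\Gamma^*$ with the quadratic form $(g,x)\mapsto x(g)$. A subspace of dimension $\dim\Gamma$ on which this form vanishes is called \emph{Lagrangian}. The assignment
\[
(H,\omega)\mapsto\Lambda=\{(h,x):h\in H,\ x|_H=\omega(h,\cdot)\}
\]
identifies the basis of $B(\Gamma)$ with the set of Lagrangians. In these terms
\begin{equation}\label{fourier}
\ch_\Lambda(g,h)=\sum_{x:\,(g,x)\in\Lambda}(-1)^{x(h)} .
\end{equation}
For a nonzero vector $v$ on which the form vanishes, define an operator $U_v$ on $B(\Gamma)$. Put $U_v\Lambda=2\Lambda$ if $v\in\Lambda$, and $U_v\Lambda=(\Lambda\cap v^\perp)+\langle v\rangle$ otherwise.

\begin{Lem}\label{dict}
a) Inflation along a surjection $p:\Gamma\to\Gamma'$ sends $\Lambda$ to $\{(g,p^*x):(pg,x)\in\Lambda\}$.

b) Multiplication by a matrix algebra with commutator form $\omega_0$ is induced by the map $(g,x)\mapsto(g,x+\omega_0(g,\cdot))$. Multiplication by the two-point set $\Gamma/\ker\delta$ is $U_{(0,\delta)}$.

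c) Let $\Gamma=\Gamma'\oplus\langle\tau\rangle$. The crossed product $R\mapsto R\rtimes\langle\tau\rangle$ sends $\Lambda$ to the image in $\VV_{\Gamma'}$ of $\{(g,x)\in\Lambda:x(\tau)=0\}$. The multiplicity is $2$ if $(\tau,0)\in\Lambda$, and $1$ otherwise. On characters,
\begin{equation}\label{average}
\ch_{R\rtimes\langle\tau\rangle}(g,h)=\frac12\sum_{a,b\in\{0,1\}}\ch_R(g+a\tau,h+b\tau).
\end{equation}
\end{Lem}

\begin{proof}
Parts (a) and (b) follow from the definitions. For (c) there are three cases.

If $\tau\notin H$, the simple modules of the crossed product are the $\tau$-orbits on $Y$. We get one orbit, with stabilizer the image of $H$ and form $\omega$. If $\tau\in H$, each simple $R$-module extends in two ways, and $h\in H$ exchanges the two exactly when $\omega(h,\tau)=1$. So if $\omega(\cdot,\tau)\ne0$ we get one orbit, with stabilizer $\ker\omega(\cdot,\tau)/\langle\tau\rangle$. If $\omega(\cdot,\tau)=0$ we get two orbits, with stabilizer $H/\langle\tau\rangle$. In both cases the form is induced by $\omega$.

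Each case agrees with the stated rule. Formula \eqref{average} follows from the rule and \eqref{fourier}.
\end{proof}

\subsubsection{}
Take $\Gamma=E$, and identify $E^*$ with $E$ by the pairing $|g\cap h|$. Put $s_j=\{j,j+1\}$, $p_j=(s_j,0)$ and $p_j'=(s_j,s_j)$. Define linear maps $\iota,\iota':E^0\to\VV_E$ by
\[
(\iota s_j,\iota's_j)=(p_j,p_j')\ \text{ for odd $j$},\qquad (\iota s_j,\iota's_j)=(p_j',p_j)\ \text{ for even $j$}.
\]
Then $\iota\oplus\iota'$ is injective. Checking on the $s_j$, we find for the polar bilinear form
\begin{equation}\label{pairings}
\langle\iota g,\iota h\rangle=\langle\iota'g,\iota'h\rangle=|g\cap h|,\qquad\langle\iota g,\iota'h\rangle=0 .
\end{equation}
Let $[D]\subset E^0$ be the span of the arcs of $D$, and put $\Lambda(D,D')=\iota[D]\oplus\iota'[D']$. Let $C_j$ be the two-point $E$-set defined by the character $s_j\in E^*$. Let $E''$ be the group of subsets of $\{1,\dots,k\}\setminus\{j,j+1\}$, regarded as a quotient of $E$.

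\begin{Lem}\label{planar}
a) $\Lambda(D,D')$ is Lagrangian, and it corresponds to the $E$-set induced from $y(D,D')$.

b) The characters of the $\Lambda(D,D')$ are linearly independent. We may thus regard $\D\otimes\D$ as a subgroup of $B(E)$; its elements will be called \emph{planar}.

c) On planar elements, $U_{\iota s_j}=U_j\otimes1$ and $U_{\iota's_j}=1\otimes U_j$.

d) Inflation from $E''$ followed by multiplication by $C_j$ preserves planarity. It inserts the arc $\{j,j+1\}$ in both matchings.

e) The ordinary set $E/E^0$ is $D_{k/2}\otimes D_0$.
\end{Lem}

\begin{proof}
a) The two ends of an arc $\alpha$ have opposite parity. It follows that $\iota\alpha=(\alpha,I(\alpha))$ for $\alpha\in D$, and $\iota'\alpha=(\alpha,I(\alpha))$ for $\alpha\in D'$. The quadratic form vanishes on these $k$ independent vectors, and they are pairwise orthogonal by \eqref{pairings}.

b) By \eqref{fourier} it is enough to consider indicator functions. The indicator function of $\Lambda(D,D')$ is the tensor product of those of $[D]$ and $[D']$. So we need the indicator functions of the $[D]$ to be independent. Add to each subset the set of all odd indices. Then $[D]$ becomes the family of subsets containing exactly one end of each arc of $D$. Among these, the set of left ends is the unique one with the least sum, and it determines $D$. This gives triangularity.

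c) If $s_j\in D$, both sides multiply by $2$. Otherwise $\iota s_j\notin\Lambda(D,D')$. By \eqref{pairings} the operator leaves $\iota'[D']$ unchanged and replaces $[D]$ by $[U_jD]$.

d) The new Lagrangian is spanned by the old one and by $p_j,p_j'$. Inserting two adjacent indices preserves parities, and changes each $I(\alpha)$ at most by $s_j$.

e) $\Lambda(D_{k/2},D_0)$ contains all the $p_j$. So $H=E^0$ and $\omega=0$.
\end{proof}

\subsubsection{}\label{Tj}
Fix $j$, and write $\delta\in E^*$ for the character $s_j$. Let $\Gamma=E\oplus\langle\tau\rangle$, and let $p:\Gamma\to E$ be the identity on $E$ with $p(\tau)=s_j$. Let $\Gamma$ act on $\PP^1$ as follows: $\tau$ acts by $z\mapsto-z$, and $g\in E$ acts by $z\mapsto z^{-1}$ if $\delta(g)=1$ and trivially otherwise. Let $Q=\End(\C^2)$ be the corresponding $\Gamma$-algebra. Its commutator form is $a\delta(h)+b\delta(g)$ at $(g+a\tau,h+b\tau)$. The $\Gamma$-set $\{0,\infty\}$ is $p^*C_j$. Define an operator on $B(E)$ by
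\[
T_jy=\bigl((1+Q-p^*C_j)\cdot p^*y\bigr)\rtimes\langle\tau\rangle .
\]
We view a pair $(g,h)\in E\times E$ as a \emph{colouring} $c:\{1,\dots,k\}\to(\Z/2)^2$.

\begin{Lem}\label{sigma}
On planar elements $T_j=1+\sigma_j$. For planar $y$ and $w\in S_k$,
\begin{equation}\label{chw}
\ch_{wy}(c)=(-1)^{\#\{a<b\,:\ w(a)>w(b),\ c_{w(a)}=c_{w(b)}\}}\ \ch_y(c\circ w).
\end{equation}
\end{Lem}

\begin{proof}
We apply Lemma \ref{dict} to the three terms of $T_j$. The Lagrangian $p^*\Lambda$ consists of the vectors with group component $g+as_j+a\tau$ and character component $(x,x(s_j))$, where $(g,x)\in\Lambda$ and $a\in\Z/2$.

For the term $1$ we impose $x(s_j)=0$ and get the vectors $(g,x)+ap_j$. So this term is $U_{p_j}$. For the term $Q$ the character component becomes $(x+a\delta,\,x(s_j)+\delta(g))$. We impose $x(s_j)+\delta(g)=0$ and get the vectors $(g,x)+ap_j'$. So this term is $U_{p_j'}$. The third term is $U_{p_j}U_{(0,\delta)}$.

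Put $\Pi=\langle p_j,p_j'\rangle$. Both $U_{p_j}U_{(0,\delta)}$ and $U_{p_j}U_{p_j'}$ send $\Lambda$ to $(\Lambda\cap\Pi^\perp)+\Pi$ with multiplicity $|\Lambda\cap\Pi|$. Hence
\[
T_j=1-(1-U_{p_j})(1-U_{p'_j}),
\]
which is $1+\sigma_j$ by Lemma \ref{planar}(c).

Now use \eqref{average}. If $c_j=c_{j+1}$, then $\delta(g)=\delta(h)=0$, the character of $1+Q-p^*C_j$ vanishes in all four terms, and $\ch_{T_jy}(c)=0$. Otherwise it equals $2$ for $(a,b)=(0,0)$ and for $(a,b)=(\delta(g),\delta(h))$, and vanishes for the other two values. Then $\ch_{T_jy}(c)=\ch_y(c)+\ch_y(c')$, where $c'$ has the colours of $j$ and $j+1$ exchanged. This is \eqref{chw} for a simple transposition. The general case follows by induction on the length of $w$.
\end{proof}

\subsubsection{}\label{measure}
Put $\kk=\mathbb F_2(v)$, and let $\Gamma$ again be any elementary abelian $2$-group. Consider the $\kk$-linear category whose objects are $\Gamma$-algebras, with morphisms from $R$ to $R'$ given by
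\[
K_0(\text{equivariant $R'$-$R$-bimodules})\otimes\kk .
\]
Let $\G_\Gamma$ be the split Grothendieck group of linear functors from this category to finite dimensional $\kk$-spaces. By the Krull--Schmidt theorem it is free on the indecomposable functors.

A $\Gamma$-algebra $R'$ defines the functor $\N_{R'}$ sending $R$ to $K_0(\text{equivariant $R'\otimes R$-modules})\otimes\kk$. It is represented by $R'^{op}$.

\begin{Lem}\label{inj}
The map $R'\mapsto[\N_{R'}]$ embeds $B(\Gamma)$ in $\G_\Gamma$.
\end{Lem}

\begin{proof}
We show that transitive algebras are indecomposable and pairwise non-isomorphic objects of our category. Let $R$ be transitive. A simple $R$-bimodule lives on the graph of a translation of $\Gamma/H$ and is given by a character of $H$. So the simple bimodules are invertible and form a group $\Omega$ of order $|\Gamma|$. Thus $\End(R)=\kk[\Omega]$, which is a local ring.

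Let $R'$ be transitive and not Morita equivalent to $R$. Let $M_1,M_2$ be simple $R'$-$R$-bimodules. By adjunction, $M_2^*\otimes_{R'}M_1$ is the sum of those $\gamma\in\Omega$ for which $M_2\otimes\gamma\cong M_1$. The number of these is $0$ or the order of the stabilizer of $M_1$ in $\Omega$. If this order were $1$, then $M_1$ would define a fully faithful functor, and hence an equivalence by transitivity of $R'$. So the number is even. Therefore every composition $R\to R'\to R$ lies in the maximal ideal of $\kk[\Omega]$.
\end{proof}

Three operations extend from $B$ to $\G$ by precomposition. Multiplication by an algebra $R'$ is $(R'\cdot\N)(R)=\N(R'\otimes R)$. For $\Gamma=\Gamma'\oplus K$, inflation is $(\inf\N)(R)=\N(R\rtimes K)$, and the crossed product is $(\N\rtimes K)(R)=\N(\inf R)$.

Let $X$ be a smooth projective $\Gamma$-variety. Let $K(X,R)$ be the Grothendieck group of equivariant coherent $\OO_X\otimes R$-modules. Its quotient by the kernel of the Euler form is free of finite rank, by the holomorphic Lefschetz formula. Let $\N_X(R)$ be this quotient tensored with $\kk$. Then $\N_X$ is a functor of the above kind.

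\begin{Prop}\label{mu}
There is a unique invariant $\mu(Z)\in\G_\Gamma$ of $\Gamma$-varieties which is additive for decompositions into a closed stable subvariety and its complement, and equals $[\N_Z]$ for smooth projective $Z$. It has the following properties.

a) It commutes with inflation and with multiplication by a finite $\Gamma$-set. If $\Gamma$ acts on $\PP^1$ and $Q=\End(\C^2)$ is the corresponding algebra, then $\mu(\PP^1\times Z)=(1+Q)\cdot\mu(Z)$.

b) If $\Gm$ acts on $Z$ commuting with $\Gamma$, then $\mu(Z)=\mu(Z^{\Gm})$.

c) If $\Gamma=\Gamma'\oplus\langle\tau\rangle$, then $\mu(Z)\rtimes\langle\tau\rangle=\mu(Z/\tau)+\mu(Z^\tau)$ in $\G_{\Gamma'}$.
\end{Prop}

\begin{proof}
The semiorthogonal decompositions used below are given by equivariant kernels, and their functors have adjoints. They therefore persist for equivariant sheaves with coefficients in $R$, and give direct sum decompositions of the functors $\N$.

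By \cite[\S7]{Bi}, the Grothendieck group of $\Gamma$-varieties is generated by the smooth projective ones, subject only to the blow-up relations. Let $\widetilde X$ be the blow-up of $X$ along a smooth stable $Z$ of codimension $m$, with exceptional divisor $\widetilde Z$. By \cite{O}, $\N_{\widetilde X}=\N_X\oplus\N_Z^{m-1}$ and $\N_{\widetilde Z}=\N_Z^m$. So $\mu$ exists and is unique.

a) Both sides are additive, so we may take $Z$ smooth and projective. The first two claims are then immediate. The last follows from the decomposition $\langle\OO,\OO(1)\rangle$ of $D^b(\PP^1)$. Here we replace $\OO(1)$ by the equivariant bundle $\OO(1)\otimes\C^2$, whose endomorphism algebra is $Q$.

b) First, $\mu(\PP(\OO\oplus\mathcal L))=2\mu(Z_0)$ for any equivariant line bundle $\mathcal L$ on a $\Gamma$-variety $Z_0$. For smooth projective $Z_0$ this is the projective bundle theorem. In general we use induction on the dimension. It allows us to shrink $Z_0$ to a smooth variety, and then to replace it by a smooth equivariant compactification, to which $\mathcal L$ extends. Removing two sections, we see that $\mu$ vanishes on equivariant $\Gm$-torsors.

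By Rosenlicht's theorem and noetherian induction, $Z\setminus Z^{\Gm}$ has a stable stratification in which each stratum is an equivariant torsor under a quotient of $\Gm$ by a finite subgroup. This proves (b).

c) Both sides are additive. Blowing up fixed components, we see that it suffices to treat smooth projective $Z$ such that either $\tau$ acts trivially, or $Z^\tau$ is a divisor or empty. In the first case the category of $\tau$-equivariant sheaves is the sum of two copies of $Coh(Z)$. In the second case $Z/\tau$ is smooth, and the $\tau$-equivariant derived category of $Z$ has a semiorthogonal decomposition into $D^b(Z/\tau)$ and $D^b(Z^\tau)$ \cite[Theorem 4.1]{KP}.
\end{proof}

\subsubsection{}
Put $X_e=E\times^{E^0}\B_e$.

\begin{Prop}\label{springer}
The invariant $\mu(X_e)$ is the class of the $E$-set induced from $Y_e$.
\end{Prop}

\begin{proof}
We induce $\widetilde S$, $A$ and $R_e$ from $E^0$ to $E$, keeping the notation. Let $i:X\to X_e$ be the inclusion of the $\Gm$-fixed locus. It is also the fixed locus in $\widetilde S$, so $X$ is smooth and projective. By Proposition \ref{mu}(b) it suffices to show that $\N_X\cong\N_{R_e}$.

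Let $K^{gr}(R)$ be the Grothendieck group of $E\times\Gm$-equivariant coherent $\OO\otimes R$-modules on $X_e$. It is a module over $\Z[v^{\pm1}]$, the representation ring of $\Gm$. By (A) and d\'evissage, it is the Grothendieck group of finite dimensional graded equivariant $A\otimes R$-modules, and hence of graded equivariant $R_e\otimes R$-modules.

The grading of $R_e$ is inner. Indeed, on a simple factor lift $\Gm\to PGL_m$ to $GL_m$. The stabilizer of this factor in $E$ fixes the lift, because $\Hom(\Gm,\Gm)$ is torsion free. So we may transport the lift to the other factors in the orbit. Therefore, functorially in $R$,
\[
K^{gr}(R)\otimes_{\Z[v^{\pm1}]}\kk\cong\N_{R_e}(R).
\]

Stratify $X_e\setminus X$ by torsors as in the proof of Proposition \ref{mu}(b). On a stratum, some positive power of $v$ is the pull-back of an equivariant line bundle on the base. After refining the stratification, the $|E|$-th power of this bundle is equivariantly trivial. So the equivariant $K$-groups of $X_e\setminus X$ with coefficients in $R$, in all degrees, are killed by a product of elements $1-v^m$. By the localization sequence, the same holds for the kernel and cokernel of
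\[
i_*:K(X,R)[v^{\pm1}]\to K^{gr}(R).
\]
Such a product is invertible in $\kk$ and is not a zero divisor on the source. Hence $i_*$ is injective, and it becomes an isomorphism over $\kk$.

It remains to see that the Euler form on $K(X,R)$ has no kernel. Let $\xi$ lie in the kernel. Let $\mathcal P$ be the vector bundle on $\widetilde S$ corresponding to the projective cover of a simple graded equivariant $A\otimes R$-module. The equivariant Euler pairing of $\mathcal P$ with $i_*\xi$ equals that of $i^*\mathcal P$ with $\xi$, so it vanishes. These pairings are the multiplicities of the simple modules in $i_*\xi$. Hence $i_*\xi=0$, and $\xi=0$.
\end{proof}

\subsubsection{}
Say that an $E$-variety $Z$ \emph{has class} $y\in B(E)$ if $\mu(Z)=y$ and $\chi(Z^{g,h})=\ch_y(g,h)$ for all $g,h\in E$. Here $Z^{g,h}$ is the common fixed locus. This property is additive. It is unchanged on passing to the fixed locus of a commuting $\Gm$. It is compatible with inflation and with multiplication by $C_j$.

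Embed the subgroup $E_j=\langle\{j\},\{j+1\}\rangle$ in $O(2)$ as the diagonal matrices. For an $E$-variety $Z$, the variety $O(2)\times^{E_j}Z$ has an action of $O(2)\times E''$, and hence of $E$.

\begin{Lem}\label{hecke}
If $Z$ has class $y$, then $O(2)\times^{E_j}Z$ has class $T_jy$.
\end{Lem}

\begin{proof}
In the notation of \S\ref{Tj}, this variety is the quotient of $(\PP^1\setminus\{0,\infty\})\times p^*Z$ by the free action of $\tau$. So the claim about $\mu$ follows from Proposition \ref{mu}(a,c).

The Euler characteristics of fixed loci in $\PP^1\setminus\{0,\infty\}$ are given by the character of $1+Q-p^*C_j$. Those of a quotient by a free action of $\tau$ are given by the average \eqref{average}. This proves the claim about $\chi$.
\end{proof}

Let $\X(V)$ be the variety of $e$-stable isotropic flags $V_1\subset\dots\subset V_n$, with $\dim V_i=i$. In the even orthogonal case this includes both families of maximal isotropic subspaces, and $X_e=\X(V)$. In the other cases $X_e=\X(V)\times E/E^0$. We use these formulas also when $V=0$.

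We need one description of fixed points. Suppose that $V$ is the orthogonal sum of $V_+\oplus V_-$ and $V''$, where $V_\pm$ are dual isotropic Jordan blocks of size $d$. Let $\Gm$ act with weights $1,-1,0$ on $V_+,V_-,V''$. A fixed flag is a shuffle of a flag in $\X(V'')$ with a flag in $V_+\oplus V_-$. The latter is determined by the signs of its $d$ successive weights, and every sequence of signs occurs. Thus
\begin{equation}\label{torus}
\X(V)^{\Gm}\ \text{ consists of }\ 2^d\binom nd\ \text{ copies of }\ \X(V'').
\end{equation}
Applying this to the pairs of blocks in $V^{bad}$ accounts for the factor $\beta$ in \eqref{formula}. So until the end of \S\ref{endproof} we assume that $V^{bad}=0$.

\begin{Prop}\label{isplanar}
The variety $X_e$ has a planar class.
\end{Prop}

\begin{proof}
We use induction on $n$. If $n=0$, then $X_e=E/E^0$, and Lemma \ref{planar}(e) applies. This includes the case $k=0$, where $X_e$ is a point.

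Let $n>0$. For $\lambda_j>0$ let $v_j$ span $\ker e\cap V^{(j)}$, and let $l$ be the last index with $\lambda_l=\lambda_j$. Define $Z_j\subset X_e$ by the conditions
\[
V_1\subset\langle v_j,\dots,v_l\rangle,\qquad V_1\not\subset\langle v_{j+1},\dots,v_l\rangle .
\]
The $Z_j$ are disjoint. Their union is stable under the torus $\Gm$ of the $\mathfrak{sl}_2$-triple and contains all its fixed points. So it suffices to show that each $Z_j$ has a planar class; the class of $X_e$ is then their sum. We use descending induction on $j$.

Suppose that $j=l$, so $V_1=\langle v_j\rangle$. If $\lambda_j=1$, this line is not isotropic and $Z_j$ is empty. Otherwise, passing to $V_1^\perp/V_1$ identifies $Z_j$ with $X_{e'}$, where $e'$ has $\lambda_j$ replaced by $\lambda_j-2$. The new sequence is still decreasing, so induction on $n$ applies.

Suppose that $j<l$, and put $d=\lambda_j=\lambda_{j+1}$. Then $V^{(j)}\oplus V^{(j+1)}=\C^2\otimes V^{(j)}$, and $O(2)\times E''$ acts on $X_e$. Projecting $V_1$ to $\langle v_j,v_{j+1}\rangle=\C^2$ gives an equivariant map
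\[
Z_j\cup Z_{j+1}\to\PP(\C^2),
\]
whose fibre over $\langle v_{j+1}\rangle$ is $Z_{j+1}$. The anisotropic lines in $\C^2$ form a single orbit, with stabilizer $E_j$. So their preimage is $O(2)\times^{E_j}Z_{j+1}$. It has a planar class by Lemmas \ref{hecke} and \ref{sigma}.

Consider the preimage of the two isotropic lines. Let $SO(2)=\Gm$ act in the natural way over one line, and by the inverse action over the other. This action commutes with $E$. Its fixed points are the flags in \eqref{torus} whose first step lies in $V_+\oplus V_-=V^{(j)}\oplus V^{(j+1)}$. A reflection in $E_j$ reverses all the signs. So the fixed locus consists of $2^{d-1}\binom{n-1}{d-1}$ copies of $C_j\times X_{e''}$, where $e''$ has the blocks $j$ and $j+1$ removed. It has a planar class by induction on $n$ and Lemma \ref{planar}(d).

Thus $Z_j\cup Z_{j+1}$ and $Z_{j+1}$ have planar classes, and hence so does $Z_j$.
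\end{proof}

\subsubsection{}\label{endproof}
It remains to compute the character. For a partition $\nu$ with only good parts, let $V_\nu$ be a space with a nilpotent of type $\nu$. Put $n_\nu=\lfloor|\nu|/2\rfloor$ and $f(\nu)=\chi(\X(V_\nu))/n_\nu!$.

\begin{Lem}\label{pf}
We have $f(\nu)=\sum_\pi\sgn(w_\pi)\,2^{|\pi|}\wt(\pi)$, the sum over the pairings of the parts of $\nu$. Moreover $f(\nu)>0$.
\end{Lem}

\begin{proof}
The function $f$ equals $1$ if $n_\nu=0$. By \eqref{torus} and the last proof, it satisfies two rules.
\begin{itemize}
\item[(i)] If $\nu_j=\nu_{j+1}=d$, then $f(\nu)=\frac{2^d}{d!}f(\nu'')$, where $\nu''$ has these two parts removed.
\item[(ii)] If the parts are distinct, then $n_\nu f(\nu)=\sum_{j:\,\nu_j\ge2}f(\nu^j)$, where $\nu^j$ has $\nu_j$ replaced by $\nu_j-2$.
\end{itemize}
These rules determine $f$ and show that it is positive. We check them for the sum.

For (i), exchange the labels $j$ and $j+1$. This preserves the weight of $\pi$ and reverses its sign, unless the two indices are paired with each other or are both unpaired. The remaining terms give the sum for $\nu''$, multiplied by $2r(d,d)+u(d)^2$ for even $d$ and by $2r(d,d)$ for odd $d$. Both factors equal $2^d/d!$.

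For (ii), write $n_\nu$ as the sum of $(\nu_i+\nu_j)/2$ over the pairs of $\pi$ and of $\lfloor\nu_l/2\rfloor$ over the unpaired indices. Then use
\[
\tfrac{a+b}2\,r(a,b)=r(a-2,b)+r(a,b-2)\quad(a>b),\qquad \lfloor a/2\rfloor u(a)=u(a-2)\quad(a\ge2).
\]
The first identity is Pascal's rule; its last term is an empty sum when $b\le2$.
\end{proof}

Let $c=(g,h)$ be a colouring. For each of the four colours $a$, let $\nu^{(a)}$ consist of the nonzero $\lambda_i$ of that colour. A flag fixed by $g$ and $h$ is a shuffle of flags in the four common eigenspaces. Hence
\begin{equation}\label{shuffle}
\chi(\X(V)^{g,h})=n!\prod_a f(\nu^{(a)})\quad\text{if }\sum_a n_{\nu^{(a)}}=n,
\end{equation}
and the fixed locus is empty otherwise. To obtain $\chi(X_e^{g,h})$ we multiply by $\eta(c)$, where $\eta=1$ in the even orthogonal case and $\eta=\ch_{E/E^0}$ in the other cases.

On the other hand, Lemma \ref{planar}(d,e) gives the character of $D_{k/2}\otimes D_t$, and \eqref{chw} then gives that of $\langle\pi\rangle$. It vanishes at $c$ unless both members of each pair of $\pi$ have the same colour. In that case $\pi$ is a union of pairings $\pi_a$ of the $\nu^{(a)}$, and
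\[
\ch_{\langle\pi\rangle}(c)=\eta(c)\prod_a\sgn(w_{\pi_a})\,2^{|\pi_a|}.
\]
Such $\pi$ exist exactly when $\sum_a n_{\nu^{(a)}}=n$. By Lemma \ref{pf} and \eqref{shuffle}, the right hand side of \eqref{formula} therefore has character $\chi(X_e^{g,h})$.

By Proposition \ref{isplanar} and Lemma \ref{planar}(b), this right hand side is the class of $X_e$. By Proposition \ref{springer} and Lemma \ref{inj}, it is the $E$-set induced from $Y_e$. Induction from $E^0$ to $E$ preserves the pairs $(H,\omega)$, so Theorem \ref{thmY}(b) follows. \qed

\medskip
We have also shown, for any $e$, that
\begin{equation}\label{char}
\ch_{Y_e}(g,h)=\chi(\B_e^{g,h}),\qquad g,h\in E^0 .
\end{equation}

\subsubsection{Proof of Corollary \ref{cells}}
The first statement follows from (B). For the second, let $(H_1,\omega_1)$ and $(H_2,\omega_2)$ be two orbits for an elementary abelian $2$-group $\Gamma$. Let $H_{12}$ be the radical of $\omega_1-\omega_2$ on $H_1\cap H_2$. The number of simple bimodules between the two orbits is
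\[
|\Gamma/(H_1+H_2)|\cdot|H_{12}|=|\Lambda_1\cap\Lambda_2| .
\]
Its ratio to $|\Gamma|$ is unchanged by inflation and by induction, so we may compute this ratio for $E$ in place of $F$. Finally, $[D_1]\cap[D_2]$ consists of the unions of cycles of $D_1\cup D_2$, and likewise for $D_1',D_2'$. \qed

\subsection{Proof of Theorem \ref{thmL}}
If $k=0$ there is nothing to prove, so let $k>0$. Write $\one=\{1,\dots,k\}$. Every $\Lambda(D,D')$ contains $\iota\one=(\one,0)$ and $\iota'\one=(\one,\one)$. Let $K\subset E^0$ be generated by $\one$ and the kernel of $E^0\to F$. For each orbit of $Y_e$, the group $K$ lies in $H$ and in the radical of $\omega$.

\subsubsection{}
If $e$ has at most two good blocks, then $E^0/K$ is cyclic. So all the forms $\omega$ vanish, and $Y_e$ is an ordinary set by Theorem \ref{thmY}(a).

\subsubsection{}
Suppose that the good blocks have distinct sizes. Then $F=\pi_0(F)\times F^\circ$, and the kernel of $E^0\to\pi_0(F)$ lies in $K$. Put $\Gamma=E^0/K$. We can write $F=\Gamma\times F'$, and by Theorem \ref{thmY}(a) the set $Y_e$ is inflated from a centrally extended $\Gamma$-set $\bar Y$. Thus
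\[
J_\cc\cong K_\Gamma(\bar Y\times\bar Y)\otimes R(F'),
\]
where $R(F')$ is the representation ring. It suffices to replace $\bar Y$ by an ordinary $\Gamma$-set.

Let $L\subset\VV_E$ be the span of the $p_j$, and $L'$ the span of the $p_j'$. The quadratic form vanishes on both, and $L\cap L'=0$.

\begin{Lem}\label{split}
Each $\Lambda(D,D')$ is the sum of its intersections with $L$ and $L'$.
\end{Lem}

\begin{proof}
To an arc $\{i<j\}$ of $D$ add the arcs lying immediately beneath it. These arcs divide the interval $(i,j)$ into intervals of even length. So the result is a sum of elements $s_m$ with $m\equiv i\pmod 2$, and $\iota$ sends it into $L$ or into $L'$. The elements obtained in this way form a basis of $[D]$. The same argument applies to $D'$.
\end{proof}

We have $\VV_\Gamma=M^\perp/M$, where $M=(K\oplus0)+\langle(\one,\one)\rangle$. The first summand of $M$ lies in $L$ and the second in $L'$, and
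\[
M^\perp=L\oplus\bigl(L'\cap(K\oplus0)^\perp\bigr).
\]
So $L$ and $L'$ induce complementary Lagrangians in $\VV_\Gamma$, the first of which is $\Gamma\oplus0$. Let $\theta$ be the isometry of $\VV_\Gamma$ which fixes $\Gamma\oplus0$ pointwise and carries the second Lagrangian to $0\oplus\Gamma^*$. By Theorem \ref{thmY}(b) and Lemma \ref{split}, $\theta$ carries the Lagrangian of each orbit of $\bar Y$ to one of the form $H\oplus H^\perp$. This is the Lagrangian of the ordinary set $\Gamma/H$.

By \cite[Corollary 1.2 and \S10]{ENO}, every isometry of $\VV_\Gamma$ comes from an invertible bimodule category over $\mathrm{Vec}_\Gamma$. Tensoring with it is an autoequivalence of the $2$-category of module categories, and acts on their Lagrangians by the given isometry. The equivariant bimodules over a $\Gamma$-algebra form the monoidal category of endofunctors of its module category. So this monoidal category is unchanged when $\bar Y$ is replaced by the ordinary set $\theta\bar Y$. This proves the untwisted conjecture for $\cc$.

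\subsubsection{}
Finally, suppose that $e$ has at least three good blocks and that $\lambda_j=\lambda_{j+1}>0$. Choose a third index $l$ with $\lambda_l>0$. Put $s=\{j,j+1\}$ and $t=\{j,l\}$. The image of $s$ lies in $F^\circ$. We claim that
\begin{equation}\label{ineq}
0\le\chi(\B_e^{s,t})<\chi(\B_e^{t}).
\end{equation}
By \eqref{torus} we may check this when $V^{bad}=0$.

In the orthogonal case $s$ and $t$ have at least three common eigenspaces of odd dimension, so $\B_e^{s,t}$ is empty. Also $\chi(\B_e^t)>0$ by \eqref{shuffle}.

In the symplectic case let $\nu$ consist of the other nonzero parts. By \eqref{shuffle}, the two Euler characteristics are $n!$ times
\[
u(\lambda_j)u(\lambda_l)\cdot u(\lambda_{j+1})f(\nu)\qquad\text{and}\qquad f(\lambda_j,\lambda_l)\cdot f(\nu\cup\lambda_{j+1}).
\]
Lemma \ref{pf} gives $f(\lambda_j,\lambda_l)>u(\lambda_j)u(\lambda_l)$. Moreover $f(\nu\cup\lambda_{j+1})\ge u(\lambda_{j+1})f(\nu)>0$. Indeed, by \eqref{char} for the partition $\nu\cup\lambda_{j+1}$, these two numbers are proportional to the size of a finite set and to the number of fixed points of a permutation of it. This proves \eqref{ineq}.

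By \eqref{char}, $\chi(\B_e^t)$ is the number of points $y\in Y_e$ fixed by $t$, and $\chi(\B_e^{s,t})$ is the sum of $(-1)^{\omega_y(s,t)}$ over these points. So \eqref{ineq} gives points $y,y'$ fixed by $t$ with $\omega_y(s,t)\ne\omega_{y'}(s,t)$.

Let $x$ be any basis element of $J_\cc$ between the orbits of $y$ and $y'$, and let $\rho$ be its projective representation. Then $s$ and $t$ anticommute in $\rho$, so $F^\circ$ acts nontrivially on $\rho\otimes\rho^*$. The tensor powers of $\rho\otimes\rho^*$ occur in the diagonal fibres of the powers of $xx^*$. Hence the powers of $xx^*$ involve infinitely many basis elements.

For an ordinary $F$-set $Y$, on the other hand, between any two orbits there is the trivial line bundle $x$ on an orbit in $Y\times Y$. The group $F^\circ$ acts trivially on the fibres of all powers of $xx^*$, so these involve only finitely many basis elements. An isomorphism of based rings matches the orbits, since they correspond to the summands of the unit. Therefore $J_\cc$ is not isomorphic to $K_F(Y\times Y)$. \qed

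\begin{thebibliography}{BGLL}
\footnotesize

\bibitem[BGLL]{BGLL} D.~Bergh, S.~Gorchinskiy, M.~Larsen, V.~Lunts, \emph{Categorical measures for finite group actions}, J. Algebraic Geom. 30 (2021).

\bibitem[Be]{Be} R.~Bezrukavnikov, \emph{Perverse sheaves on affine flags and nilpotent cone of the Langlands dual group}, Israel J. Math. 170 (2009).

\bibitem[Be1]{Be1} R.~Bezrukavnikov, \emph{On tensor categories attached to cells in affine Weyl groups}, Adv. Stud. Pure Math. 40 (2004).

\bibitem[Be2]{Be2} R.~Bezrukavnikov, \emph{On two geometric realizations of an affine Hecke algebra}, Publ. Math. IH\'ES 123 (2016).

\bibitem[BDD]{BDD} R.~Bezrukavnikov, S.~Dawydiak, G.~Dobrovolska, \emph{On the structure of the affine asymptotic Hecke algebras}, Transform. Groups 28 (2023).

\bibitem[BKK]{BKK} R.~Bezrukavnikov, I.~Karpov, V.~Krylov, \emph{A geometric realization of the asymptotic affine Hecke algebra}, arXiv:2312.10582.

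\bibitem[BL]{BL} R.~Bezrukavnikov, I.~Losev, \emph{Dimensions of modular irreducible representations of semisimple Lie algebras}, J. Amer. Math. Soc. 36 (2023).

\bibitem[BM]{BM} R.~Bezrukavnikov, I.~Mirkovi\'c, \emph{Representations of semisimple Lie algebras in prime characteristic and the noncommutative Springer resolution}, Ann. of Math. 178 (2013).

\bibitem[BO]{BO} R.~Bezrukavnikov, V.~Ostrik, \emph{On tensor categories attached to cells in affine Weyl groups II}, Adv. Stud. Pure Math. 40 (2004).

\bibitem[Bi]{Bi} F.~Bittner, \emph{The universal Euler characteristic for varieties of characteristic zero}, Compos. Math. 140 (2004).

\bibitem[BLL]{BLL} A.~Bondal, M.~Larsen, V.~Lunts, \emph{Grothendieck ring of pretriangulated categories}, Int. Math. Res. Not. (2004).

\bibitem[ENO]{ENO} P.~Etingof, D.~Nikshych, V.~Ostrik, \emph{Fusion categories and homotopy theory}, Quantum Topol. 1 (2010).

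\bibitem[H]{H} D.~K.~Hoang, \emph{Geometry of the fixed points loci and discretization of Springer fibers in classical types}, arXiv preprint.

\bibitem[K]{K} D.~Kim, \emph{Euler characteristic of Springer fibers}, Transform. Groups 24 (2019).

\bibitem[KP]{KP} A.~Kuznetsov, A.~Perry, \emph{Derived categories of cyclic covers and their branch divisors}, Selecta Math. 23 (2017).

\bibitem[LP]{LP} T.~Lam, P.~Pylyavskyy, \emph{Temperley--Lieb pfaffinants and Schur $Q$-positivity conjectures}, Adv. Math. 218 (2008).

\bibitem[L]{L} G.~Lusztig, \emph{Cells in affine Weyl groups IV}, J. Fac. Sci. Univ. Tokyo Sect. IA Math. 36 (1989).

\bibitem[L2]{L2} G.~Lusztig, \emph{Discretization of Springer fibres}, arXiv preprint.

\bibitem[O]{O} D.~Orlov, \emph{Projective bundles, monoidal transformations, and derived categories of coherent sheaves}, Russian Acad. Sci. Izv. Math. 41 (1993).

\bibitem[Pa]{Pa} J.~Parkinson, \emph{Lusztig's asymptotic algebra and a cell factorisation for the second lowest two-sided cell in type $\tilde B_n$}, arXiv:2610.25771.

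\bibitem[QX]{QX} Y.~Qiu, N.~Xi, \emph{The based rings of two-sided cells in an affine Weyl group of type $\tilde B_3$}, I--III, arXiv preprints.

\bibitem[Sp]{Sp} N.~Spaltenstein, \emph{Classes unipotentes et sous-groupes de Borel}, Lecture Notes in Math. 946, Springer, 1982.

\bibitem[TV]{TV} G.~Tabuada, M.~Van den Bergh, \emph{Noncommutative motives of separable algebras}, Adv. Math. 303 (2016).

\bibitem[X]{X} N.~Xi, \emph{The based ring of two-sided cells of affine Weyl groups of type $\tilde A_{n-1}$}, Mem. Amer. Math. Soc. 157 (2002).

\bibitem[XZ]{XZ} X.~Xie, Q.~Zhou, \emph{Number of left cells in the second lowest two-sided cell}, arXiv:2610.35795.

\end{thebibliography}

\end{document}
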